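\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theo}{Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{propoC}{Proposition C}
\newtheorem*{propoD}{Proposition D}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\fl}{\operatorname{fl}}\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cL}{\mathcal L}\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}\newcommand{\lle}{\preccurlyeq}

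\title[Subconvexity and equidistribution in the level aspect]{Size of Rankin-Selberg $L$-functions and quantum unique ergodicity in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A subconvexity bound is proved for $L(\frac12,\pi\times\tau)$, where $\tau$ is a fixed cusp form on $\GL_2$ and $\pi$ is a cusp form on $\GL_3$ which is Steinberg at the primes dividing a large square-free integer. It applies to $L(\frac12,\Ad f\times g)$ in the level of $f$. As a consequence, quantum unique ergodicity in the level aspect holds with a power saving, for holomorphic newforms of any level and for Maass newforms of square-free level. The new inputs are a test vector of parahoric level in the unramified representations of $\GL_4$ and an estimate for correlations of Steinberg functions on a finite Grassmannian.
\end{abstract}

\maketitle
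\tableofcontents

\section{Introduction and statement of the results}

We start from the following theorem, which settles a conjecture of E.~Kowalski, P.~Michel and J.~VanderKam (\cite[Conjecture 1.5]{KoMiVa}). Let $\mu$ be the hyperbolic probability measure on $\mathcal Y:=\mathrm{SL}_2(\Z)\backslash\mathbb H$. For a newform $f$ of level $N$, weight $k$ and trivial nebentypus, let $\mu_f$ be the image on $\mathcal Y$ of the probability measure on $\Gamma_0(N)\backslash\mathbb H$ proportional to $y^{k-2}|f(z)|^2\,dx\,dy$.

\begin{theo}[P. Nelson (2011), P. Nelson-A. Pitale-A. Saha (2014)]
Let $\phi$ be a Hecke-Maass cusp form or an incomplete Eisenstein series on $\mathcal Y$. There are $\delta_1,\delta_2>0$ such that, for holomorphic $f$,
\[
\mu_f(\phi)-\mu(\phi)\ll_\phi (N/N_0)^{-\delta_1}(\log Nk)^{-\delta_2},
\]
where $N_0$ is the largest square-free divisor of $N$.
\end{theo}

The proofs (\cite{Ne1}, \cite{NePiSa}) build on the method of R.~Holowinsky and K.~Soundararajan (\cite{HoSo}). For square-free $N$, and so for prime $N$, they save only a power of $\log N$. A power saving then amounts to a subconvexity bound for the degree six Rankin-Selberg $L$-function $L(\frac12,\Ad f\times g)$, where $g$ is fixed and $\Ad f$ is the adjoint lift of $f$ to $\GL_3$. Its conductor is $N^4$ and its convexity bound is $N^{1+\eps}$. This problem is left open in \cite[Section 1.1]{NePiSa}.

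For the degree four $L$-function $L(\frac12,f\times g)$, subconvexity in the level of $f$ was obtained in \cite{KoMiVa}, sharpened by G.~Ricotta (\cite{Ri}) and extended to all aspects of $f$ by P.~Michel and A.~Venkatesh (\cite{MiVe}). The general triple product bounds of Y.~Hu, P.~Michel and P.~Nelson (\cite{HuMiNe}) exclude the case $f\times f\times g$. Our first result gives the power saving. We allow Maass newforms, for which $k=0$. We set $t_f:=k$ if $f$ is holomorphic and $t_f:=1+\lambda_f$ if $f$ is a Maass form of Laplace eigenvalue $\lambda_f$.

\begin{theoA}
There are absolute constants $A,\delta>0$ with the following property. Let $f$ be a newform of level $N$ and trivial nebentypus, and let $\phi\in C_c^\infty(\mathcal Y)$.
\begin{enumerate}
\item If $N$ is square-free and $f$ is holomorphic or Maass then, for any $\eps>0$,
\[
\mu_f(\phi)-\mu(\phi)\ll_{\phi,\eps}t_f^A\,N^{-\frac1{400}+\eps}.
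\]
\item If $N$ is arbitrary and $f$ is holomorphic then $\mu_f(\phi)-\mu(\phi)\ll_\phi k^AN^{-\delta}$.
\end{enumerate}
\end{theoA}

\begin{remark}
Equidistribution for Maass newforms of large level was raised as a question in \cite{Ne1}. A logarithmic rate for Maass forms of level one is obtained in \cite{EQ}, where an extension to square-free levels is announced. Theorem A gives no saving in the weight or eigenvalue aspects.
\end{remark}

Theorem A follows from our \textbf{main result}, in which $C(\cdot)$ is the analytic conductor.

\begin{theoB}
Let $q$ be square-free. Let $\pi$ be a unitary cuspidal representation of $\GL_3(\A_\Q)$ such that $\pi_p$ is an unramified twist of the Steinberg representation for every $p\mid q$. Let $\tau$ be a unitary cuspidal representation of $\GL_m(\A_\Q)$ with $m\in\{1,2\}$, and set $R:=C(\pi)C(\tau)/q^2$. Then, for an absolute constant $A$ and any $\eps>0$,
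\[
L\left(\tfrac12,\pi\times\tau\right)\ll_\eps R^A\,q^{m\left(\frac12-\frac1{400}\right)+\eps}.
\]
In particular, if $f$ is a newform of square-free level $q$ and trivial nebentypus, and $g$ is any fixed newform, then
\[
L\left(\tfrac12,\Ad f\times g\right)\ll_{g,\eps}t_f^A\,q^{1-\frac1{200}+\eps}.
\]
\end{theoB}

\begin{remark}
The convexity exponent is $m/2$, and the saving has not been optimized. The main case is $m=2$. The case $m=1$ is needed for the continuous spectrum in Theorem A. For symmetric squares of holomorphic forms of prime level, it is the subject of a preprint of R.~Munshi (\cite{Mu}). P.~Mitra (\cite{Mit}) treats symmetric squares of certain forms of level $p^2$ with non-trivial nebentypus.
\end{remark}

The proof studies the period of a cusp form in $\pi$ against an Eisenstein series on $\GL_4$ induced from $4/m$ copies of $\tau$. The period is estimated by amplification (\cite{DuFrIw}) in a relative trace formula on the larger group. This strategy is due to S.~Marshall and P.~Nelson (\cite{Ma}, \cite{Ne2}; see also \cite{HuNe}, \cite{Ya}), and its use with Eisenstein series is due to P.~Nelson (\cite{Ne3}). These works need a conductor which does not drop, whereas the Steinberg representation of $\GL_3(\Q_p)$ has conductor $p^2$ rather than $p^3$.

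Our \textbf{first input} is a test vector for this situation. Let $J_p\subset\GL_4(\Z_p)$ be the stabilizer of the plane $P_0:=\langle e_1,e_2+e_4\rangle$ of $\F_p^4$. Its index is about $p^4$. The forms on $\GL_4$ fixed by $\prod_{p\mid q}J_p$ therefore make up a family of size about $q^4$, which is the square of the convexity bound on $\GL_4\times\GL_3$. The next proposition shows that this level suffices to detect the $L$-value. The norms and the local integral $Z$ are recalled in sections \ref{forms} and \ref{RS}.

\begin{propoC}
Let $\Pi$ be an unramified generic unitary representation of $\GL_4(\Q_p)$ with Satake parameters of modulus at most $p^{1/4}$. Let $\pi$ be an unramified unitary twist of the Steinberg representation of $\GL_3(\Q_p)$. There are a $J_p$-fixed Whittaker function $W$ of $\Pi$ and an Iwahori-fixed Whittaker function $W'$ of $\pi$, the latter independent of $\Pi$, such that $\|W\|,\|W'\|\ll1$ and
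\[
Z(z,W,W')=c_p\,p^{4z-2}L\left(\tfrac12+z,\Pi\times\pi\right)
\]
for a constant $c_p$ with $|c_p|\asymp1$.
\end{propoC}

Our \textbf{second input} controls the off-diagonal terms. Let $V:=\langle e_1,e_2,e_3\rangle\subset\F_p^4$ and let $\cO$ be the set of planes $P\subset\F_p^4$ with $P\not\subset V$ and $e_4\notin P$. Each $P\in\cO$ defines a flag of $V$,
\[
\fl(P)=(V_1,V_2):=\big(P\cap V,\ (P+\F_pe_4)\cap V\big),
\]
and each flag arises $p-1$ times. A function on flags is a \textbf{Steinberg function} if it sums to zero over the flags with any given $V_1$, and over those with any given $V_2$. Its $L^2$-norm is taken for the uniform probability measure. For an invertible $4\times4$ matrix $\gamma$, we define a row and a column by
\[
\eta(\gamma):=(\gamma_{4j})_{j\le3},\qquad b(\gamma):=\big((\gamma^{-1})_{i4}\big)_{i\le3}.
\]
A flag is \textbf{exceptional} for $\gamma\in\GL_4(\F_p)$ if $\eta(\gamma)$ is non-zero and vanishes on $V_1$, or if $b(\gamma)$ is non-zero and lies in $V_2$.

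\begin{propoD}
Let $\gamma\in\GL_4(\F_p)$ satisfy $\gamma_{44}(\gamma^{-1})_{44}\ne0$ and $(\eta(\gamma),b(\gamma))\neq(0,0)$. For any Steinberg functions $u$ and $u'$,
\[
\frac1{p^4}\sum_{\substack{P\in\cO\cap\gamma^{-1}\cO\\ \fl(P)\text{ not exceptional}}}u(\fl P)\,\overline{u'(\fl\gamma P)}\ll p^{-1/4}\|u\|\,\|u'\|.
\]
\end{propoD}

The exceptional flags and the cusps are both handled by the Rankin-Selberg integral on $\GL_3\times\GL_3$, which shows that a cusp form has little mass on them (lemma \ref{mass}).

\medskip\noindent\textbf{Notations.}
We write $\A$ for the adeles of $\Q$ and $\psi$ for the standard character of $\A/\Q$. We set $G:=\GL_4$ and $H:=\GL_3$. The group $\GL_{n-1}$ is embedded in the upper left corner of $\GL_n$, and $N_n$ is the upper unipotent subgroup. The $e_i$ are the standard columns and the $e_i^*$ the standard rows. For a column $x$ of length three, $n(x):=\left(\begin{smallmatrix}1_3&x\\0&1\end{smallmatrix}\right)$. Haar measures at finite places give volume one to the integral points. Global $L$-functions have no archimedean factor, and $L^\Sigma$ also omits the factors in $\Sigma$. The absolute constant $A$ may change from line to line. Finally,
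\[
X\lle Y\quad\text{means}\quad |X|\ll_\eps R^Aq^\eps Y\ \text{ for every }\eps>0.
\]
This notation absorbs a bounded factor for each prime at which $\pi$ or $\tau$ ramifies.

\section{A review of automorphic forms on $\GL_n$}\label{forms}

In this section $n\le4$.

\subsection{Whittaker models}
Let $\sigma$ be an irreducible generic unitary representation of $\GL_n(\Q_v)$. On its Whittaker model, the norm defined by
\[
\|W\|^2:=\int_{N_{n-1}\backslash\GL_{n-1}}|W(h)|^2\,dh
\]
is invariant (\cite{Be}, \cite{Ba}). Hence, for a non-negative function $\Phi$ on rows,
\begin{equation}\label{s=1}
\int_{N_n\backslash\GL_n}|W(g)|^2\Phi(e_n^*g)|\det g|\,dg\asymp\|W\|^2\int\Phi .
\end{equation}

\subsection{Newvectors}
Let $v=p$ and let $K_1(p^c)$ be the subgroup of $\GL_n(\Z_p)$ whose last row is $e_n^*$ modulo $p^c$. If $\sigma$ has conductor $p^c$ then its $K_1(p^c)$-fixed vectors form a line, spanned by $W^\circ$ with $W^\circ(1)=1$. Let $\alpha$ be the list of inverse roots of $L(s,\sigma)^{-1}$, let $s_\nu$ be the Schur polynomial, and let $\delta_n$ be the modular character of the Borel subgroup. By \cite{Mat}, for $a=\mathrm{diag}(p^{\nu_1},\dots,p^{\nu_{n-1}},1)$,
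\begin{equation}\label{new}
W^\circ(a)=\begin{cases}\delta_n(a)^{1/2}s_\nu(\alpha)&\text{if }\nu_1\ge\dots\ge\nu_{n-1}\ge0,\\0&\text{otherwise.}\end{cases}
\end{equation}
Cauchy's identity gives $\|W^\circ\|\ll1$ when all $|\alpha_i|\le p^{5/14}$. At every place, the exponents of a unitary cuspidal representation are bounded by $\frac7{64}$ on $\GL_2$ and by $\frac5{14}$ on $\GL_3$ (\cite{KiSa}, \cite[Theorem 1]{BlBr}).

\subsection{The Steinberg representation}\label{stein}
An unramified unitary twist $\pi$ of the Steinberg representation of $H(\Q_p)$ has conductor $p^2$. Let $I\subset H(\Z_p)$ be the subgroup of matrices which are upper triangular modulo $p$. The $I$-fixed vectors form a line $\mathbb CW'$, no larger parahoric subgroup fixes a non-zero vector, and
\begin{equation}\label{coef}
\langle\pi(w)W',W'\rangle=(-p)^{-\mathrm{length}(w)}\|W'\|^2
\end{equation}
for any permutation matrix $w$ (\cite{Bo}). Scalar units act trivially, so:
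\begin{equation}\label{nofix}
\text{for }x\in\Z_p^3,\ \{k\in H(\Z_p):kx\equiv x\bmod p\}\text{ fixes no non-zero vector.}
\end{equation}

\subsection{Eisenstein series}
Let $\tau$ be as in Theorem B, with central character trivial on $\R_{>0}$. Set $r:=4/m$ and $[G]:=\R_{>0}G(\Q)\backslash G(\A)$. For $\lambda\in\R^r$ with $\sum\lambda_j=0$, let $\Pi_\lambda$ be the irreducible representation unitarily induced from $\bigotimes_j\tau|\det|^{i\lambda_j}$. A smooth vector $\mathbf v\in\Pi_\lambda$ defines an Eisenstein series $E(\mathbf v)$ on $[G]$, of uniform moderate growth (\cite{MoWa}, \cite{La}). Its constant term along the parabolic subgroup of type $(3,1)$ is orthogonal to the cusp forms on $H$.

The spectral decomposition (\cite[Chapter VI]{MoWa}) gives Bessel's inequality: for $F$ bounded and compactly supported on $[G]$,
\begin{equation}\label{bessel}
\int\sup_{\substack{\mathbf v\in\Pi_\lambda\\\|\mathbf v\|\le1}}\Big|\int_{[G]}E(\mathbf v)F\Big|^2d\lambda\ll\|F\|_2^2 .
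\end{equation}

If the $\lambda_j$ are distinct, the Whittaker coefficient $W$ of $E(\mathbf v)$ identifies $\Pi_\lambda$ with its Whittaker model. Suppose that $W=\prod W_v$, with $W_p=W_p^\circ$ outside a finite set $\Sigma$ containing $\infty$ and the ramified places. Then
\begin{multline}\label{norm}
\|\mathbf v\|^2=e^{O(|\Sigma|)}\Big(\operatorname*{res}_{s=1}L^\Sigma(s,\tau\times\tilde\tau)\Big)^r\\
\times\prod_{j\ne j'}\big|L^\Sigma(1+i\lambda_j-i\lambda_{j'},\tau\times\tilde\tau)\big|\prod_{v\in\Sigma}\|W_v\|^2 .
\end{multline}
This combines the formula for the Petersson norm on $\tau$ (\cite{JaSh}), the formula for the Whittaker coefficient of an Eisenstein series (\cite{Sh}) and the unitarity of the Jacquet integral (\cite[Appendix A]{FeLaOf}).

\section{A review of Rankin-Selberg $L$-functions}\label{RS}

\subsection{Convexity bounds}
The function $L(s,\pi\times\tau)$ is entire, and its analytic conductor is $\ll q^{2m}R^A$ (\cite{BuHe}). The bounds of X.~Li (\cite{Li}) at the edge of the critical strip give
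\begin{equation}\label{convex}
L\left(\tfrac12+z,\pi\times\tau\right)\lle q^{m(\frac12-\Re z)}(1+|z|)^A\qquad(|\Re z|\le\tfrac12)
\end{equation}
and $L(1+\eps,\pi\times\tilde\pi)\lle1$. The coefficients of the last series are non-negative. So the Hecke eigenvalues at unramified primes $\ell$ satisfy
\begin{equation}\label{RSbound}
\sum_{\ell\le x}|\lambda_\pi(\ell)|^2\lle x\qquad(x\le q).
\end{equation}

\subsection{Local integrals}
Let $W$ and $W'$ be Whittaker functions, for $\psi$ and $\bar\psi$ respectively, of representations $\Pi$ of $G(\Q_v)$ and $\pi$ of $H(\Q_v)$. For $\Re z$ large, set
\[
Z(z,W,W'):=\int_{N_3\backslash H}W(h)W'(h)|\det h|^z\,dh .
\]
At a prime $p$, the quotient of $Z$ by $L(\frac12+z,\Pi\times\pi)$ is a polynomial in $p^{\pm z}$ (\cite{JPSS}). Let $\alpha$ and $\beta$ be the inverse roots attached to $\Pi$ and $\pi$. If $\pi$ is ramified then $\beta$ has at most two entries, so \eqref{new} and Cauchy's identity give
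\begin{equation}\label{cauchy}
\sum_{a=\mathrm{diag}(p^{\nu_1},p^{\nu_2},1)}W^\circ(a)W'^\circ(a)\frac{|\det a|^z}{\delta_3(a)}=\prod_{i,j}\big(1-\alpha_i\beta_jp^{-\frac12-z}\big)^{-1}.
\end{equation}
If $\pi$ is unramified then $Z(z,W^\circ,W'^\circ)$ is the same product. This product equals $L(\frac12+z,\Pi\times\pi)$ whenever $\Pi$ or $\pi$ is unramified.

\subsection{Global integrals}
Set $[H]:=H(\Q)\backslash H(\A)$. Let $\varphi\in\pi$ be a smooth cusp form with Whittaker function $W'=\prod W'_v$. For $s>1$ and a non-negative Schwartz function $\Phi=\prod\Phi_v$, one has (\cite{JaSh})
\begin{multline}\label{33}
\int_{[H]}|\varphi(x)|^2\sum_{0\ne\eta\in\Q^3}\Phi(\eta x)|\det x|^s\,dx\\
=\prod_v\int_{N_3\backslash H(\Q_v)}|W'_v(h)|^2\Phi_v(e_3^*h)|\det h|^s\,dh,
\end{multline}
and the unramified factors are those of $L(s,\pi\times\tilde\pi)$.

\begin{lemma}\label{unfold}
Let $E=E(\mathbf v)$ have Whittaker function $W$ and let $w\in C_c^\infty(\R_{>0})$. Then
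\[
\int_{[H]}E(h)\varphi(h)w(|\det h|)\,dh=\int_{N_3(\A)\backslash H(\A)}W(h)W'(h)w(|\det h|)\,dh .
\]
\end{lemma}
\begin{proof}[Proof of lemma \ref{unfold}]
Let $P_3\subset H$ be the stabilizer of $e_3^*$. Fourier expansion along the $n(x)$ gives
\[
E(h)=E_0(h)+\!\!\sum_{\gamma\in P_3(\Q)\backslash H(\Q)}\!\!E_1(\gamma h),\qquad E_1(g):=\int_{(\Q\backslash\A)^3}E(n(x)g)\bar\psi(x_3)\,dx .
\]
The constant term $E_0$ contributes nothing. By integration by parts, $\sum_\gamma|E_1(\gamma h)|$ has moderate growth, so we may unfold to $P_3(\Q)\backslash H(\A)$.

We insert $\varphi(h)=\sum_{\gamma\in N_3(\Q)\backslash P_3(\Q)}W'(\gamma h)$ and unfold to $N_3(\Q)\backslash H(\A)$. This step is also absolutely convergent. Indeed, in Iwasawa coordinates, $E_1W'$ is bounded by a function of moderate growth times a rapidly decreasing function of $(a_1/a_2,a_2/a_3,a_3)\in\A^3$, and $w$ forces $|a_1/a_2||a_2/a_3|^2|a_3|^3\asymp1$. Integration over $N_3(\Q)\backslash N_3(\A)$ then turns $E_1$ into $W$.
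\end{proof}

\section{Proof of Theorem A}

In this section we assume Theorem B.

\subsection{The Watson-Ichino formula}
Let $g$ be an $L^2$-normalized Hecke-Maass cusp form or a unitary Eisenstein series on $\mathcal Y$, of eigenvalue $\frac14+t^2$. In the second case, $L(\frac12,\Ad f\times g)$ means $|L(\frac12+it,\Ad f)|^2$.

\begin{theorem}[T. Watson, A. Ichino, P. Nelson-A. Pitale-A. Saha]
Let $f$ be as in either part of Theorem A and let $C$ be the conductor of $\Ad f$. Then
\begin{equation}\label{watson}
|\mu_f(g)|^2\ll_\eps\big(t_f(1+|t|)\big)^AN^{-1+\eps}\Big(\frac N{\sqrt C}\Big)^{\frac7{32}}\left|L\left(\tfrac12,\Ad f\times g\right)\right| .
\end{equation}
If $p^n\,\|\,N$ then the $p$-part of $C$ is at most $p^{n+1}$, with equality when $n=1$.
\end{theorem}

This is the formula of \cite{Wa} and \cite{Ic}, or Rankin-Selberg unfolding when $g$ is an Eisenstein series. The local factors are computed in \cite[Section 4]{Ne1} for square-free levels. For all levels they are computed and bounded in \cite[Sections 1.3--1.6 and Theorem 3.1]{NePiSa}. We have inserted Stirling's formula, the convexity bound for $L(\frac12,g)$, the exponent $\frac7{64}$ and the usual lower bounds on the line $\Re s=1$ (\cite{HoLo}).

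\subsection{End of the proof}
Write $N=qN_2$, where $q$ is the product of the primes dividing $N$ exactly once. Then $N_2^{1/4}\le N/\sqrt C\le N_2$. If $q>1$ then $f$ is not dihedral, so $\Ad f$ is cuspidal, and it is Steinberg at each $p\mid q$ (\cite{GeJa}). We estimate the $L$-value in \eqref{watson} either by Theorem B or by the convexity bound $C^{1/2+\eps}$. This gives
\[
|\mu_f(g)|^2\ll_\eps\big(t_f(1+|t|)\big)^AN^\eps\min\Big(N_2^Aq^{-\frac1{200}},\,N_2^{-\frac{25}{128}}\Big),
\]
and the convexity bound alone gives this when $q=1$. The minimum is at most $N^{-1/200}$ if $N_2=1$, and it is always at most a fixed negative power of $N$. The spectral coefficients of $\phi$ decay faster than any power of $1+|t|$. Integrating the spectral expansion of $\phi$ against $\mu_f$ proves Theorem A.\qed

\section{The period and its test vectors}

\subsection{Proof of Proposition C}
Set $K:=H(\Z_p)$. Let $W'$ be $I$-fixed with $\|W'\|=\|W'^\circ\|$. For a lattice $\cL=g\Z_p^4$, put $W_\cL:=\Pi(g)W^\circ$. Let
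\[
\mathcal M:=\langle e_1,\ e_2+e_4,\ pe_2,\ pe_3\rangle
\]
be the inverse image of $P_0$ in $\Z_p^4$. The image of $p\Z_p^4$ in $\mathcal M/p\mathcal M$ is the plane $P_1=\langle pe_2,pe_3\rangle$. Let $\mathcal X$ be the set of lattices $p\mathcal M\subset\cL\subset\mathcal M$ such that $\cL/p\mathcal M$ is a plane meeting $P_1$ in a line. The group $J_p$ permutes $\mathcal X$, so it fixes
\[
W:=p^{-3/2}\sum_{\cL\in\mathcal X}W_\cL .
\]

\subsubsection*{The norm of $W$}
We have $|\mathcal X|=p(p+1)^2$. Two distinct lattices of $\mathcal X$ have relative position $(1,0,0,-1)$ if their planes meet in a line, and $(1,1,-1,-1)$ otherwise. For a given lattice, the first case occurs $O(p^2)$ times. By Macdonald's formula, the spherical function of $\Pi$ at these two positions is $O(p^{-3+1/2})$ and $O(p^{-4+1})$. Thus
\[
\|W\|^2\ll1+p^2p^{-5/2}+p^3p^{-3}\ll1 .
\]

\subsubsection*{The lattices which do not contribute}
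Suppose that $p\,e_4^*(\cL)\,e_4\subset\cL$. Write $\cL=t\,h\,n(x)\Z_p^4$ with $t$ scalar and $h\in H(\Q_p)$. The assumption says that $px\in\Z_p^3$. So $W_\cL$ is fixed by a conjugate of a group of the form \eqref{nofix}. The linear form $Z(z,W_\cL,\cdot)$ is invariant under this conjugate, and therefore vanishes.

This applies to $\cL\in\mathcal X$ if $pe_2\in\cL$, since then $pe_4\in\cL$. It also applies if the image of $\cL$ in $P_0$ is $\F_pe_1$, since then $e_4^*(\cL)\subset p\Z_p$ and $p^2e_4\in\cL$. The remaining lattices are
\[
\langle pe_1,\ p^2e_2,\ p(e_3+t_1e_2),\ t_2e_1+(1+pt_3)e_2+e_4\rangle\qquad(t_1,t_2,t_3\bmod p).
\]
Each of them is a translate by an element of $I$ of
\[
\cL_1:=d\,n(p^{-2}e_2)\Z_p^4,\qquad d:=\mathrm{diag}(p,p^2,p).
\]
Consequently $Z(z,W,W')=p^{3/2}Z(z,W_{\cL_1},W')$.

\subsubsection*{The contribution of $\cL_1$}
Set $W'':=\pi(d^{-1})W'$. A change of variables gives
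\[
Z(z,W_{\cL_1},W')=p^{4z}\int_{N_3\backslash H}\psi(p^{-2}h_{32})W^\circ(h)W''(h)|\det h|^z\,dh .
\]
Write $h=ak$, with $k\in K$ and $a$ a diagonal matrix of powers of $p$. By \eqref{new}, $a_3\in\Z_p$. If $p\mid a_3$ then $\psi(p^{-2}a_3k_{32})$ depends only on $ke_2\bmod p$, and the integral over $k$ vanishes by \eqref{nofix}. So $a_3=1$. Define
\[
\mathcal A:=\int_K\psi(p^{-2}k_{32})\pi(k)\,dk .
\]
The vector $\mathcal AW''$ is fixed by $K_1(p^2)$, so it equals $c\,W'^\circ$ for some $c\in\mathbb C$. By \eqref{cauchy},
\[
Z(z,W,W')=c\,p^{3/2+4z}L\left(\tfrac12+z,\Pi\times\pi\right).
\]

\subsubsection*{The size of $c$}
The operator $\mathcal A^*\mathcal A$ is the integral of $\pi(k)$ against the average of $\psi(p^{-2}y(k-1)e_2)$ over the primitive rows $y\in\Z_p^3$. This average is
\[
(1-p^{-3})^{-1}\big(\mathbf 1_{ke_2\equiv e_2\bmod p^2}-p^{-3}\,\mathbf 1_{ke_2\equiv e_2\bmod p}\big).
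\]
The second term acts as zero by \eqref{nofix}. The group $K':=\{k\in K:ke_2\equiv e_2\bmod p^2\}$ has index $p^6(1-p^{-3})$. Hence $\|\mathcal AW''\|^2$ is $(p^3-1)^{-2}$ times the average of $\langle\pi(k)W',W'\rangle$ over $dK'd^{-1}$.

The last group lies in $K$, and its image modulo $p$ is the group $\GL_2(\F_p)$ acting on $\langle e_1,e_3\rangle$. A proportion $1/(p+1)$ of it lies in $I$. The rest lies in $Iw_0I$, where the transposition $w_0=(1\,3)$ has length three. By \eqref{coef},
\[
|c|^2=\frac1{(p^3-1)^2}\cdot\frac{1-p^{-2}}{p+1}\asymp p^{-7}.
\]
So $c_p:=p^{7/2}c$ satisfies $|c_p|\asymp1$.\qed

\subsection{The global test vectors}\label{global}
From now on $\pi$ and $\tau$ are as in Theorem B. We assume that $q$ is large, that $R\le q^2$, that $\tau$ is unramified at each $p\mid q$, and that the central character of $\tau$ is trivial on $\R_{>0}$. These assumptions are justified in section \ref{principle}.

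Let $S$ be the set of primes $p\nmid q$ at which $\pi$ or $\tau$ ramifies, and let $\Sigma:=\{\infty\}\cup S\cup\{p\mid q\}$. Let $\Lambda$ be the set of $\lambda\in\R^r$ such that
\[
\sum\lambda_j=0,\qquad|\lambda_j|\le(\log q)^{-2},\qquad|\lambda_j-\lambda_{j'}|\ge(\log q)^{-3}\quad(j\ne j').
\]
Its measure is $\gg(\log q)^{-6}$. For $\lambda\in\Lambda$ we choose Whittaker functions $W_v$ of $\Pi_\lambda$ and $W_v'$ of $\pi$ as follows. The $W'_v$ will not depend on $\lambda$.

Outside $\Sigma$ we take the normalized spherical vectors. At $p\mid q$ we take the vectors of Proposition C. At $\infty$ we take those of lemma \ref{arch}.

At $p\in S$ we use a unipotent average, as in \cite{BoKrLe}. Let $p^c$ and $p^{c'}$ be the conductors of $\pi_p$ and $\Pi_{\lambda,p}$. Take $W'_p:=W'^\circ$ and
\[
W_p:=p^{-3c}\sum_{x\in p^{-c}\Z_p^3/\Z_p^3}\bar\psi(x_3)\,\Pi_{\lambda,p}(n(x))W^\circ .
\]
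This vector is fixed by the principal congruence subgroup of level $p^{c'+2c+1}$, which we denote by $J_p$. On $H$ it equals $W^\circ(h)\mathbf 1_{e_3^*h\equiv e_3^*\bmod p^c}$. Hence $\|W_p\|\ll1$, and $Z(z,W_p,W'_p)$ is $\mathrm{vol}(K_1(p^c))$ times the product in \eqref{cauchy}. Its quotient by the local $L$-factor is a polynomial in $p^{\pm z}$, so this quotient has the form
\[
\mathrm{vol}(K_1(p^c))\prod_\xi\big(1-\xi p^{-\frac12-z}\big).
\]
Here $\xi$ runs over some of the at most twelve inverse roots of the local $L$-factor. They satisfy $|\xi|\le p^{\frac7{64}+\frac5{14}}$, and $\frac7{64}+\frac5{14}<\frac12$.

Let $\varphi\in\pi$ and $\mathbf v_\lambda\in\Pi_\lambda$ correspond to these choices. Put $E_\lambda:=E(\mathbf v_\lambda)$ and $J_p:=G(\Z_p)$ for $p\notin\Sigma$. We use \eqref{norm} together with the convexity bound $(s-1)L(s,\tau\times\tilde\tau)\ll R^A$ near $s=1$. Multiplying the local results gives:

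\begin{proposition}\label{vectors}
The vector $\mathbf v_\lambda$ is fixed by $\prod_pJ_p$, and $\|X\mathbf v_\lambda\|\lle1$ for each fixed $X\in U(\mathfrak{gl}_4)$. Moreover,
\[
Z_\lambda(z):=\prod_vZ(z,W_v,W'_v)=B_\lambda(z)\,q^{4z-2}\prod_{j=1}^rL\left(\tfrac12+z+i\lambda_j,\pi\times\tau\right),
\]
where $B_\lambda$ is entire and bounded in vertical strips, $B_\lambda(z)\lle1$ for $|\Re z|\le\frac12$, and $B_\lambda(0)^{-1}\lle1$.
\end{proposition}

\subsection{Localizing the determinant}
Fix a smooth $w\ge0$, supported in $[\frac12,2]$, with $\sum_{D\in2^\Z}w(y/D)=1$. Set
\[
\varphi_D(x):=\varphi(x)\,w(|\det x|/D),\qquad D^*:=\max(D,1/D).
\]
With $\widehat w(z):=\int_0^\infty w(y)y^{-z-1}dy$, lemma \ref{unfold} gives
\[
\int_{[H]}E_\lambda\varphi_D=\frac1{2i\pi}\int\widehat w(z)D^{-z}Z_\lambda(z)\,dz
\]
on any vertical line. By \eqref{convex}, $Z_\lambda(z)\lle(1+|z|)^A$ for $\Re z=\pm\frac12$. Therefore
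\begin{equation}\label{dyadic}
\int_{[H]}E_\lambda\varphi_D\lle(D^*)^{-1/2},\qquad\sum_{D\in2^\Z}\int_{[H]}E_\lambda\varphi_D=Z_\lambda(0).
\end{equation}
For the identity, sum the terms $D\ge1$ on $\Re z=\frac12$ and the others on $\Re z=-\frac12$. The function $\widehat w(z)/(1-2^{-z})$ has a single pole, at $z=0$, with residue one.

\section{Correlations of Steinberg functions}

This section proves Proposition D. We may assume that $p$ is odd. Write $\eta=\eta(\gamma)$, $b=b(\gamma)$ and $c:=\gamma_{44}(\gamma^{-1})_{44}\neq0$. The identity $\gamma\gamma^{-1}=1$ gives $\eta(b)=1-c$. Replacing $P$ by $P^\perp$ and $\gamma$ by ${}^t\gamma^{-1}$ preserves the statement and exchanges $\eta$ and $b$. So we may assume that $\eta\ne0$.

\subsection{Affine coordinates}
Let $\mathbf A:=\{x\in V:\eta(x)=1\}$, an affine plane. If $P\in\cO$ and $\eta$ does not vanish on $P\cap V$ then
\[
P=\langle x,\ e_4-\gamma_{44}y\rangle
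\]
for a unique pair $(x,y)\in\mathbf A^2$. The second vector spans $P\cap\gamma^{-1}V$. Modulo this vector, $\gamma^{-1}e_4$ is congruent to $y^*:=cy+b\in\mathbf A$. The conditions $P\in\cO$ and $\gamma P\in\cO$ thus become $x\ne y$ and $x\ne y^*$.

The flag $\fl(P)$ corresponds to the point $x$ and the direction $[x-y]$ of a line of $\mathbf A$ through it. The flag $\fl(\gamma P)$ corresponds to $(P\cap\gamma^{-1}V,\,P+\F_p\gamma^{-1}e_4)$, and hence to $(y,[x-y^*])$. In these coordinates we have to estimate
\[
\mathcal B:=p^{-4}\sum_{x,y}u(x,[x-y])\,\overline{u'(y,[x-y^*])},
\]
where $x\ne y,y^*$, and where $b\notin\langle x,y\rangle$ if $b\ne0$. For each $x$, the sum of $u(x,\cdot)$ over the $p+1$ directions is zero. We normalize $\|u\|=\|u'\|=1$, so that $\sum|u|^2$ and $\sum|u'|^2$ are $O(p^3)$.

\subsection{The case $b=0$}
Here $y^*=y$, and we sum over the lines $\mathbf l\subset\mathbf A$ and the points $x\ne y$ of $\mathbf l$. Adding the terms $x=y$ costs $O(1/p)$. By the Steinberg property, $\sum_{x\in\mathbf l}u(x,\mathbf l)=-u(\infty_{\mathbf l},\mathbf l)$, where $\infty_{\mathbf l}$ is the point at infinity of $\mathbf l$. The Cauchy-Schwarz inequality gives
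\[
\mathcal B\ll p^{-1}+p^{-4}\cdot p^{3/2}\cdot p^2\ll p^{-1/2}.
\]

\subsection{The case $b\ne0$ and $c=1$}
Now $y^*=y+b$ is a translate of $y$. Choose coordinates on $\mathbf A$ in which $b=(0,1)$. The summation condition is $x_1\ne y_1$. We describe a point on a non-vertical line by its abscissa, the slope $\theta$ and the intercept $\rho$. Doing so for $x$ and for $y^*$, we get
\[
\mathcal B=p^{-4}\sum_{x_1\ne y_1}\sum_{\theta,\rho}u(x_1,\theta,\rho)\,\overline{u'\Big(y_1,\ \theta-\frac1{x_1-y_1},\ \rho+\frac{x_1}{x_1-y_1}\Big)} .
\]
Expand in Fourier series in $(\theta,\rho)$. The zero frequency of $u$ is $-p^{-2}\sum_{x_2}u(x,[b])$, by the Steinberg property. Its mean square over $x_1$ is $O(1/p)$, so it contributes $O(p^{-1/2})$.

By Parseval's identity, it remains to bound, for $(k,l)\ne(0,0)$, the operator norm of the matrix
\[
\mathbf M_{x_1,y_1}:=\frac{\mathbf 1_{x_1\ne y_1}}p\exp\Big(\frac{2i\pi}p\cdot\frac{lx_1-k}{x_1-y_1}\Big).
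\]
The diagonal entries of $\mathbf M\mathbf M^*$ are at most $1/p$. Since $lx_1-k$ vanishes for at most one $x_1$, every other entry is $p^{-2}$ times an exponential sum whose phase is a rational function with one or two simple poles. By Weil's bound it is $O(p^{-3/2})$. Hence $\|\mathbf M\|\ll p^{-1/4}$.

\subsection{The case $c\ne1$}
Take $b/(1-c)$ as the origin of $\mathbf A$, so that $y^*=cy$. The summation condition says that the matrix $g$ with columns $x,y$ lies in $\GL_2(\F_p)$. The two factors in $\mathcal B$ are
\[
U_1(g):=u(ge_1,[g(e_1-e_2)]),\qquad U_2(g):=u'(ge_2,[g(e_1-ce_2)]),
\]
and both have bounded mean square. The function $U_i$ is right invariant under the torus $\{t_i(z):=1+(z-1)Q_i,\ z\in\F_p^\times\}$, where
\[
Q_1:=-(e_1-e_2)e_2^*,\qquad Q_2:=(e_1-ce_2)e_1^*
\]
are idempotents of rank one with $\operatorname{tr}(Q_1Q_2)=c$.

Decompose the right regular representation. Since $\det t_1(z)=z$, the only one-dimensional constituent which contributes is the trivial one. By the Steinberg property,
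\[
\sum_gU_1(g)=-(p-1)\sum_{x\ne0}u(x,[x])\ll p^{7/2},
\]
so the trivial constituent contributes $O(p^{-1/2})$.

Consider an irreducible representation of dimension $>1$, with character $\chi$ and central character $\omega$. Let $\mathrm{pr}_1$ and $\mathrm{pr}_2$ be the projections onto the vectors fixed by the two tori. Since $\|\mathrm{pr}_2\mathrm{pr}_1\|^2\le\operatorname{tr}(\mathrm{pr}_1\mathrm{pr}_2)$, it is enough to prove that
\begin{equation}\label{trace}
\sum_{z,z'\in\F_p^\times}\chi\big(t_1(z)t_2(z')\big)\ll p^{3/2}.
\end{equation}

A non-scalar conjugacy class is determined by its trace $a$ and its determinant $n$. It has $p^2+O(p)$ elements, and $|\chi(a,n)|\le2$. On scalars, $|\chi|\le p+1$. The matrix $t_1(z)t_2(z')$ is scalar only for $z=z'=1$, and it has
\[
a=(1-c)(z+z')+c(1+zz'),\qquad n=zz'.
\]
So, with $\Delta(a,n):=(a-c-cn)^2-4(1-c)^2n$, the left-hand side of \eqref{trace} is
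\[
O(p)+\sum_{a,n}\chi(a,n)+\sum_{a,n}\chi(a,n)\left(\frac{\Delta(a,n)}p\right).
\]
The first sum is $O(p)$, because $\chi$ has mean zero on the group. In the second, we use $\chi(ta,t^2n)=\omega(t)\chi(a,n)$ and average over $t\in\F_p^\times$. Over $\overline\F_p$,
\[
\Delta(ta,t^2n)=\prod_\pm\Big(cn\,t^2-\big(a\pm2(1-c)\sqrt n\big)t+c\Big).
\]
As $c\ne0,1$, the two factors are coprime and do not vanish at $t=0$. They can both have a double root only if $a=0$. For $a\ne0$ there is thus a simple non-zero root, and Weil's bound gives
\[
\sum_t\omega(t)\left(\frac{\Delta(ta,t^2n)}p\right)\ll\sqrt p .
\]
The classes with $a=0$ contribute $O(p)$. This proves \eqref{trace} and Proposition D.\qed

\section{Proof of Theorem B}

\subsection{Principle of the proof}\label{principle}
Under the assumptions of section \ref{global}, we shall prove that
\begin{equation}\label{goal}
\int_\Lambda|Z_\lambda(0)|^2\,d\lambda\lle L^{-1},\qquad\text{where }L:=q^{1/50}.
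\end{equation}
Let us check that this implies Theorem B. We may remove from $q$ the primes at which $\tau$ ramifies, and move a twist $|\det|^{it}$ from $\tau$ to $\pi$. This replaces $R$ by $O(R^A)$. If then $R>q$, or if $q$ is bounded, the theorem follows from \eqref{convex}. So suppose that $R\le q$ and that $q$ is large.

Let $\mathsf m$ be the maximum of $|e^{z^2}L(\frac12+z,\pi\times\tau)|$ on the imaginary axis, attained at $it_0$. We may assume that $\mathsf m\ge1$, and then $t_0^2\ll\log q$. By \eqref{convex} and the three lines theorem, the function is $O(\mathsf m)$ for $|\Re z|\le1/\log q$. So its derivative on the axis is $O(\mathsf m\log q)$, and
\[
\left|L\left(\tfrac12+it,\pi\times\tau\right)\right|\ge\mathsf m/2\qquad\text{for }|t-t_0|\le(\log q)^{-2}.
\]
We apply \eqref{goal} to $\pi\otimes|\det|^{it_0}$, which multiplies $R$ by at most a power of $\log q$. Proposition \ref{vectors} gives $\mathsf m^{2r}\lle q^{4-1/50}$. Since $r=4/m$, this is Theorem B.

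\subsection{The mass of the cusp form}
Let $\cF$ be a fundamental domain for $H(\Z)\backslash H(\R)$, invariant under $\R_{>0}$ and contained in a Siegel set. Then $\cF\times H(\widehat\Z)$ is a fundamental domain for $[H]$. For $x\in\cF$, the matrix $\hat x:=|\det x|^{-1/3}x$ has Iwasawa coordinates $a_1\gg a_2\gg a_3$ with $a_1a_2a_3=1$. Set
\[
\hgt(x):=\max(a_1,1/a_3),\qquad\cF_D:=\{x\in\cF:D/2\le|\det x|\le2D\}.
\]
Let $\rho(x)^2$ be the integral of $|\varphi(xk)|^2$ over $k\in H(\widehat\Z)$. For $d\mid q$, an integral row $\eta$ and an integral column $b$, let $\rho(x;\eta,d)^2$ and $\rho'(x;b,d)^2$ be the same integral restricted to
\[
\eta ke_1\equiv0\bmod d\qquad\text{and to}\qquad e_3^*k^{-1}b\equiv0\bmod d
\]
respectively. With $s:=1+\eps$, define
\[
M(x)^2:=\sum_{d\mid q}d\,\bigg(\sum_{\eta\ne0}\frac{\rho(x;\eta,d)^2}{|\eta\hat x|^{3s}}+\sum_{b\ne0}\frac{\rho'(x;b,d)^2}{|\hat x^{-1}b|^{3s}}\bigg).
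\]

\begin{lemma}\label{mass}
For every $D>0$,
\[
\int_{\cF_D}\rho(x)^2\hgt(x)^3\,dx\ll\int_{\cF_D}M(x)^2\,dx\lle1 .
\]
\end{lemma}
\begin{proof}[Proof of lemma \ref{mass}]
The first inequality comes from the terms $d=1$, $\eta=e_3^*$ and $b=e_1$.

For the second, we apply \eqref{33}. Take $\Phi_\infty$ Gaussian. Take for $\Phi_p$ the characteristic function of $p\Z_p\times\Z_p^2$ if $p\mid d$, and of $\Z_p^3$ otherwise. After integration over $\R_{>0}$, the left-hand side of \eqref{33} is
\[
\asymp\int_{\cF_D}\sum_{\eta\ne0}\rho(x;\eta,d)^2|\eta\hat x|^{-3s}\,dx .
\]
On the right-hand side, the places outside $\Sigma$ give $L^\Sigma(s,\pi\times\tilde\pi)\lle1$.

Let $p\in\Sigma$. If $W'_p$ is fixed by the principal congruence subgroup of level $p^n$, the local integrand is supported on $|a_1/a_2|,|a_2/a_3|\le p^n$ and $|a_3|\le1$. There $|\det h|\le p^{3n}$. By \eqref{s=1}, the local integral is $\ll p^{3n\eps}\|W'_p\|^2\int\Phi_p$. We may take $n=1$ when $p\mid q$.

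At infinity, the local integral is
\[
\ll\int_{\mathrm O(3)}\int_{N_2\backslash\GL_2}|W'_\infty(hk)|^2|\det h|^{\eps}\,dh\,dk .
\]
On $\mathrm{diag}(a_1,a_2,1)$, the element $E_{12}E_{23}^2$ of $U(\mathfrak{gl}_3)$ multiplies any Whittaker function by a constant times $a_1a_2$. So this integral is bounded by the square of a fixed Sobolev norm of $W'_\infty$, which is $\lle1$ by lemma \ref{arch}. The whole product is thus $\lle1/d$.

For the sum over $b$, apply the same argument to $\varphi({}^tx^{-1})$, with the congruence on the third coordinate. By Schur's lemma this involution multiplies the norm on each local Whittaker model by a constant. The product of these constants is one, because the Petersson norm is preserved.
\end{proof}

\subsection{The relative trace formula}
Fix a compact neighbourhood $\mathcal U$ of the identity in $G(\R)/\R_{>0}$, so small that
\begin{equation}\label{small}
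g_{44}(g^{-1})_{44}\ne0\qquad\text{for }g\in\mathcal U\mathcal U^{-1}.
\end{equation}
A parametrix for a power of an elliptic operator (\cite[Section 4]{Ar}) provides a fixed $X\in U(\mathfrak{gl}_4)$ and fixed continuous functions $\mathsf f_1,\mathsf f_2$, supported in $\mathcal U$, such that
\[
\mathbf v_\lambda=\Pi_\lambda(\mathsf f_1)X\mathbf v_\lambda+\Pi_\lambda(\mathsf f_2)\mathbf v_\lambda .
\]
Let $\mathsf e=\prod\mathsf e_p$ with $\mathsf e_p:=\mathrm{vol}(J_p)^{-1}\mathbf 1_{J_p}$. Let $T$ be a Hecke operator at primes outside $\Sigma$, viewed as a $G(\widehat\Z)$-bi-invariant function. Let $T(\lambda)$ be its eigenvalue on $\mathbf v_\lambda$.

Let $\Psi$ be the restriction of $\varphi_D$ to a bounded range of heights. We apply \eqref{bessel} to the functions
\[
F_i(g):=\int_{[H]}\Psi(x)\sum_{\gamma\in G(\Q)}\big(\mathsf f_i\otimes(T*\mathsf e)\big)(x^{-1}\gamma g)\,dx .
\]
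Unfolding and using proposition \ref{vectors}, we obtain
\begin{equation}\label{rtf}
\int_\Lambda\Big|T(\lambda)\int_{[H]}E_\lambda\Psi\Big|^2d\lambda\lle\|F_1\|_2^2+\|F_2\|_2^2 .
\end{equation}
Fix $i$. Write $\mathsf f^*(g):=\overline{\mathsf f(g^{-1})}$ and $\mathsf k:=\mathsf f_i*\mathsf f_i^*$. Then $\|F_i\|_2^2=\mathcal Q(T*T^*)$, where
\begin{align*}
\mathcal Q(\kappa)&:=\iint_{[H]^2}\Psi(x)\overline{\Psi(y)}\sum_{\gamma\in G(\Q)}\big(\mathsf k\otimes(\kappa*\mathsf e)\big)(x^{-1}\gamma y)\,dx\,dy\\
&=\sum_{\gamma\in G(\Q)}\kappa(\gamma)\iint_{\cF^2}\mathsf k(x^{-1}\gamma y)\,\mathcal B_\gamma(x,y)\,dx\,dy
\end{align*}
and
\[
\mathcal B_\gamma(x,y):=\iint_{H(\widehat\Z)^2}\Psi(xk)\overline{\Psi(yk')}\prod_{p\in\Sigma}\mathsf e_p(k^{-1}\gamma k')\,dk\,dk' .
\]

At the primes of $S$ we only use $\prod_{p\in S}\sup\mathsf e_p\ll R^A$. Let $p\mid q$. The group $H(\F_p)$ acts transitively on $\cO$, and $\fl(kP_0)=(\langle ke_1\rangle,\langle ke_1,ke_2\rangle)$. By section \ref{stein}, $\Psi(xk)$ is a Steinberg function of this flag. The integral at $p$ is the sesquilinear form
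\begin{equation}\label{form}
(u',u)\longmapsto\frac{[G(\Z_p):J_p]}{|\cO|^2}\sum_{P\in\cO\cap\gamma^{-1}\cO}u'(\fl\gamma P)\,\overline{u(\fl P)},
\end{equation}
in which $u$ comes from $y$ and the leading factor is $\asymp p^{-4}$. This form has norm $O(1)$, and so has any of its subsums. In particular,
\begin{equation}\label{trivial}
\mathcal B_\gamma(x,y)\lle\rho(x)\rho(y).
\end{equation}

Below we always have $\frac14\le|\det\gamma|\le4$ and $x,y\in\cF_D$. So $x^{-1}\gamma y$ is confined to a fixed compact set $\Omega=\Omega^{-1}\subset G(\R)$.

\begin{lemma}\label{count}
Let $\kappa\ge0$ be $G(\widehat\Z)$-bi-invariant and let $Y\ge2$. The kernel
\[
\sum_{\gamma\in G(\Q)}\kappa(\gamma)\mathbf 1_\Omega(x^{-1}\gamma y)
\]
defines an operator of norm $\ll\|\kappa\|_1D^*Y^2\log Y$ on $L^2(\{x\in\cF_D:\hgt(x)\le Y\})$.
\end{lemma}
\begin{proof}[Proof of lemma \ref{count}]
Each coset $\gamma G(\Z)$ contains at most
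\[
\nu(y):=\#\{\gamma'\in G(\Z):y^{-1}\gamma'y\in\Omega\Omega\}
\]
contributing elements. So the kernel is at most $\|\kappa\|_1\nu(y)$, and by symmetry at most $\|\kappa\|_1\nu(x)$.

Put $t:=|\det y|^{1/3}$. In a Siegel set, $y$ is $\mathrm{diag}(ta_1,ta_2,ta_3,1)$ times a bounded element. Counting the possible entries of $\gamma'$ gives
\[
\nu(y)\ll\delta_3(a)\prod_{i\le3}\max\Big(ta_i,\frac1{ta_i}\Big)\ll\delta_3(a)\,D^*\hgt(y)^2 .
\]
The Haar measure contains the factor $\delta_3(a)^{-1}$. Hence the integral of $\nu$ over our region is $\ll D^*Y^2\log Y$, and Schur's test gives the result.
\end{proof}

\subsection{The contribution of the cusps}
Take for $T$ the identity, and for $\Psi$ the part of $\varphi_D$ with $Y<\hgt\le2Y$. By \eqref{trivial} and lemmas \ref{mass} and \ref{count}, the right-hand side of \eqref{rtf} is $\lle D^*Y^2(\log Y)Y^{-3}$.

From now on we suppose that $D^*\le L$. We write $\varphi_D=\Psi+\Psi'$, where $\Psi$ is the part with $\hgt\le L^2$. Summing over dyadic $Y\ge L^2$ with Minkowski's inequality, and using lemma \ref{mass} again, we get
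\begin{equation}\label{tail}
\int_\Lambda\Big|\int_{[H]}E_\lambda\Psi'\Big|^2d\lambda\lle L^{-1},\qquad\|\Psi'\|_2\lle L^{-3},\qquad\|\Psi\|_2\lle1 .
\end{equation}

\subsection{Choosing the amplifier}
Let $\ell\notin\Sigma$ be a prime in $[L,2L]$. Write $[\nu_1,\dots,\nu_n]$ for the characteristic function of the double coset of $\mathrm{diag}(\ell^{\nu_1},\dots,\ell^{\nu_n})$. Set
\[
T_{\ell,1}:=\ell^{-3/2}[1,0,0,0],\qquad T_{\ell,2}:=\ell^{-2}[1,1,0,0].
\]
Their eigenvalues are the first two elementary symmetric functions of the Satake parameters. If $m=1$, the four parameters are $\tau(\ell)+o(1)$. If $m=2$, let $\omega_\tau$ be the central character of $\tau$. Then
\[
T_{\ell,1}(\lambda)=2\lambda_\tau(\ell)\cos(\lambda_1\log\ell),\qquad T_{\ell,2}(\lambda)=\lambda_\tau(\ell)^2+2\omega_\tau(\ell)\cos(2\lambda_1\log\ell).
\]
We choose $j=2$ if $m=2$ and $|\lambda_\tau(\ell)|<1$, and $j=1$ otherwise. In each case there is $x_\ell$ of modulus one such that $\Re(x_\ell T_{\ell,j}(\lambda))\ge\frac12$ for all $\lambda\in\Lambda$.

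Let $\mathcal P$ be a set of $\gg L/\log L$ such primes with the same $j$, and put
\[
T:=\sum_{\ell\in\mathcal P}x_\ell T_{\ell,j},\qquad\kappa_{\ell,\ell'}:=T_{\ell,j}*T_{\ell',j}^* .
\]
Then $|T(\lambda)|\gg L/\log L$ on $\Lambda$, and $\|\kappa_{\ell,\ell'}\|_1\ll L^4$. If $\kappa_{\ell,\ell'}(\gamma)\ne0$ then $\ell'\gamma$ and $\ell\gamma^{-1}$ are integral, and $|\det\gamma|=(\ell/\ell')^j$.

We split $\mathcal Q=\mathcal Q^{\rm diag}+\mathcal Q^{\rm off}$ according to whether or not $\gamma\in\Q^\times H(\Q)$.

\subsection{The diagonal terms}
Write $\gamma=z\gamma'$ with $z\in\Q^\times$ and $\gamma'\in H(\Q)$. Since $\ell'z$ and $\ell/z$ are integers, there are $O(1)$ values of $z$. For each of them, the sum over $\gamma'$ unfolds to a convolution on $H(\A)$ by the function $h\mapsto(\mathsf k\otimes(\kappa_{\ell,\ell'}*\mathsf e))(zh)$.

The factors of this function away from $\ell\ell'$ have total $L^1$-norm $\lle1$. Indeed, the norm at $p\mid q$ is $[G(\Z_p):J_p]/|\cO|\ll1$. Let $t_z$ be the remaining factor, which is a Hecke operator on $H$. Then
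\[
\mathcal Q^{\rm diag}(\kappa_{\ell,\ell'})\lle\sum_z\|\Psi\|_2\,\|t_z\Psi\|_2 .
\]
The operator $t_z$ is supported on a single value of $|\det h|$. So it sends $\varphi_D$ to $t_z(\pi)\varphi_{D'}$ for some $D'>0$, where $t_z(\pi)$ is its eigenvalue on $\varphi$. By \eqref{tail},
\begin{equation}\label{diag1}
\mathcal Q^{\rm diag}(\kappa_{\ell,\ell'})\lle\sum_z\big(|t_z(\pi)|+L^{-3}\|t_z\|_1\big).
\end{equation}

Up to a central translation, the function $h\mapsto[\nu_1,\dots,\nu_4](zh)$ is either zero or obtained by deleting one of the $\nu_i$. On $H$, the operators $[1,0,0]$ and $[1,1,0]$ have $L^1$-norm $\ell^2+\ell+1$ and eigenvalue of modulus $\ell|\lambda_\pi(\ell)|$. So, for $\ell\ne\ell'$,
\[
\|t_z\|_1\ll L,\qquad t_z(\pi)\ll L^{-1}(1+|\lambda_\pi(\ell)|)(1+|\lambda_\pi(\ell')|).
\]
For $\ell=\ell'$ and either value of $j$, counting common sublattices gives
\[
\kappa_{\ell,\ell}=O(1)\,[0,0,0,0]+O(\ell^{-3})\,[1,0,0,-1]+O(\ell^{-4})\,[1,1,-1,-1].
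\]
All the resulting terms on $H$ have $L^1$-norm $O(1)$, except $O(\ell^{-3})[1,0,-1]$. The operator $[1,0,-1]$ has $L^1$-norm $O(\ell^4)$ and eigenvalue $\ell^2|\lambda_\pi(\ell)|^2-\ell^2-\ell-1\ll\ell^3$. So $\|t_z\|_1\ll L$ and $t_z(\pi)\ll1$ in this case.

Summing \eqref{diag1} over $\ell$ and $\ell'$ with \eqref{RSbound}, we find that
\begin{equation}\label{diag}
\mathcal Q^{\rm diag}(T*T^*)\lle L .
\end{equation}

\subsection{The off-diagonal terms}
Let $\gamma\notin\Q^\times H(\Q)$ satisfy $\kappa_{\ell,\ell'}(\gamma)\,\mathsf k(x^{-1}\gamma y)\ne0$. The integral vectors $\eta:=\ell'\eta(\gamma)$ and $b:=\ell\,b(\gamma)$ are not both zero. The last row of $x^{-1}\gamma y$ and the last column of its inverse are bounded. Since $D^*\le L$, this gives
\begin{equation}\label{size}
|\eta\hat y|^3\ll L^4,\qquad|\hat y^{-1}b|^3\ll L^4 .
\end{equation}
For the same reason, and by \eqref{small}, $\ell\ell'\gamma_{44}(\gamma^{-1})_{44}$ is a non-zero integer of size $O(L^2)$. Let $d_3\ll L^2$ be its greatest common divisor with $q$.

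For $p\mid q/d_3$, we split the sum \eqref{form} into three parts according to $\fl(P)=(V_1,V_2)$:
\begin{itemize}
\item part 1 consists of the terms for which $\eta$ vanishes on $V_1$ modulo $p$, except that it is empty if $\eta$ is the zero vector of $\Z^3$;
\item part 2 consists of the other terms for which $b\bmod p$ lies in $V_2$, except that it is empty if $b$ is the zero vector of $\Z^3$;
\item part 0 consists of the remaining terms.
\end{itemize}
If $\eta\equiv0$ and $b\equiv0$ modulo $p$ then part 0 is empty. In all other cases, part 0 is either empty or the sum over the non-exceptional flags. So it has norm $O(p^{-1/4})$ on Steinberg functions, by Proposition D.

This writes $\mathcal B_\gamma(x,y)$ as a sum over the factorizations $q=d_0d_1d_2d_3$, where part $i$ is taken at the primes dividing $d_i$ for $i\le2$. The norm of a tensor product of forms is the product of their norms. So the term attached to a factorization is $\lle d_0^{-1/4}\rho(x)\,\varrho$, where
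\[
\varrho:=\min\big(\rho(y;\eta,d_1),\ \rho'(y;b,d_2)\big).
\]
Here $d_1=1$ if $\eta=0$, and $d_2=1$ if $b=0$. The definition of $M$ and \eqref{size} therefore give
\[
\varrho^2\lle\frac{L^4M(y)^2}{\max(d_1,d_2)}\le\frac{L^4M(y)^2}{\sqrt{d_1d_2}} .
\]
Since $d_0d_1d_2\gg q/L^2$, we conclude that
\[
\mathcal B_\gamma(x,y)\lle q^{-1/4}L^{5/2}\rho(x)M(y).
\]
We now apply lemma \ref{count} with $Y=L^2$, and then lemma \ref{mass}. As $q=L^{50}$,
\begin{equation}\label{off}
\mathcal Q^{\rm off}(\kappa_{\ell,\ell'})\lle q^{-1/4}L^{5/2}\cdot L^4\cdot L\cdot L^4=L^{-1}.
\end{equation}

\subsection{End of the proof}
There are $O(L^2)$ pairs $(\ell,\ell')$. So \eqref{diag} and \eqref{off} give $\mathcal Q(T*T^*)\lle L$. By \eqref{rtf} and the lower bound for $T(\lambda)$,
\[
\int_\Lambda\Big|\int_{[H]}E_\lambda\Psi\Big|^2d\lambda\lle L^{-1}.
\]
By \eqref{tail}, the same bound holds with $\varphi_D$ in place of $\Psi$, for each of the $O(\log q)$ values of $D$ with $D^*\le L$. By \eqref{dyadic}, the other values of $D$ contribute $\lle L^{-1/2}$ to $Z_\lambda(0)$. This proves \eqref{goal} and Theorem B.\qed

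\appendix
\section{The archimedean test vectors}

The first lemma makes a result of H.~Jacquet quantitative. Arguments of this kind appear in \cite{Ja} and \cite{Ne3}.

\begin{lemma}\label{kirillov}
Let $\sigma$ be an irreducible generic unitary representation of $\GL_n(\R)$. Let $\beta$ be a smooth function on $\GL_{n-1}(\R)$ which transforms by the Whittaker character under $N_{n-1}$ and is supported in $N_{n-1}\Omega$, with $\Omega$ compact. Then $\beta$ is the restriction of a Whittaker function $W$ of $\sigma$. For each $X\in U(\mathfrak{gl}_n)$ there is $d=d(X)$ such that
\[
\|XW\|\ll_{X,\Omega}C(\sigma)^d\,\|\beta\|_{C^d(\Omega)} .
\]
\end{lemma}
\begin{proof}[Proof of lemma \ref{kirillov}]
The existence of $W$ is \cite[Proposition 5]{Ja}. Let $\mathcal Z$ be the centre of $U(\mathfrak{gl}_n)$. Let $\mathcal I$ be the right ideal generated by the $Y-d\psi(Y)$ with $Y\in\mathrm{Lie}(N_n)$. We claim that
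\begin{equation}\label{pbw}
U(\mathfrak{gl}_n)=\mathcal I+\mathcal Z\cdot U(\mathfrak{gl}_{n-1}).
\end{equation}
Give $E_{ij}$ the degree $i-j+1$ (the Kazhdan filtration). By the Poincar\'e-Birkhoff-Witt theorem, the graded module of $U(\mathfrak{gl}_n)/\mathcal I$ is the polynomial ring in the $E_{ij}$ with $i\ge j$. We view them as the entries of a matrix with non-zero constants on the superdiagonal and zeros above it.

The variables of the first $n-1$ rows come from $U(\mathfrak{gl}_{n-1})$, and the coefficients of the characteristic polynomial come from $\mathcal Z$. The coefficient of degree $k$ is a non-zero multiple of $E_{n,n-k+1}$, plus a polynomial in the first $n-1$ rows and the $E_{nj}$ with $j>n-k+1$. So these elements generate the ring, and \eqref{pbw} follows by induction on the degree.

We have $(XW)(h)=\big((\Ad(h)X)\sigma(h)W\big)(1)$. In this expression, elements of $\mathcal I$ contribute zero. Elements of $\mathcal Z$ act by scalars bounded by a power of $C(\sigma)$. By \eqref{pbw}, the restriction of $XW$ to $\GL_{n-1}(\R)$ is thus obtained from $\beta$ by a differential operator of order at most $d$ whose coefficients are $O(C(\sigma)^d)$ on $\Omega$.
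\end{proof}

\begin{lemma}\label{arch}
In the setting of section \ref{global}, there are Whittaker functions $W_\infty$ of $\Pi_{\lambda,\infty}$ and $W'_\infty$ of $\pi_\infty$, the latter independent of $\lambda$, with the following properties. Each fixed derivative of either function has norm $\lle1$. The function $Z(z,W_\infty,W'_\infty)$ is entire, it is $\lle1$ in each fixed vertical strip, and $Z(0,W_\infty,W'_\infty)\gg R^{-A}$.
\end{lemma}
\begin{proof}[Proof of lemma \ref{arch}]
Apply lemma \ref{kirillov} to $\pi_\infty$ with a fixed $\beta$ such that $\beta(1)=1$. This defines $W'_\infty$. By Sobolev's inequality on $\GL_2(\R)$, applied to $\pi_\infty(h)XW'_\infty$, each fixed derivative of $W'_\infty$ is bounded by a power of $R$ on each fixed compact subset of $H(\R)$. In particular $|W'_\infty|\ge\frac12$ on a ball of radius $\gg R^{-A}$ about the identity.

Fix a non-negative $\beta_0\in C_c^\infty(N_3\backslash H(\R))$ with $\beta_0(1)>0$. Apply lemma \ref{kirillov} to $\Pi_{\lambda,\infty}$ with $\beta=\beta_0\overline{W'_\infty}$. This defines $W_\infty$, and
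\[
Z(z,W_\infty,W'_\infty)=\int_{N_3\backslash H(\R)}\beta_0(h)|W'_\infty(h)|^2|\det h|^z\,dh
\]
has the stated properties.
\end{proof}

\end{document}
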